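# Geometric height inequality for algebraic solutions of differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety over a complex function field $F$ of one variable, and $D$ a simple normal crossings divisor. We prove that the algebraic solutions of any first order system of differential equations on $X$ satisfy Vojta's inequality
$$h_{K+D}(P)\le N^{(1)}_D(P)+d(P)+\varepsilon\,h_A(P)+O(1)$$
outside a proper closed subset. The dimension of $X$, the degree of $P$ and the singularities of the system are arbitrary. For curves tangent to a foliation of any rank we also prove an inequality in which the genus does not appear.

## 0. Introduction

Fix the function field $F$ of a smooth complex projective curve $B$. Consider a smooth projective geometrically irreducible variety $X$ over $F$, with canonical class $K$, and a simple normal crossings divisor $D$ on it. Choose a smooth projective model $\mathcal X\to B$ on which the closure $\mathcal D$ of $D$ has simple normal crossings. A point $P\in X(\bar F)$ gives a curve $C_P\subset\mathcal X$, with normalization $f:\tilde C_P\to\mathcal X$ of genus $g$. Its height, discriminant and truncated counting function are
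$$h_L(P)=\frac{\mathcal L\cdot C_P}{[F(P):F]},\qquad d(P)=\frac{2g-2}{[F(P):F]},\qquad N^{(1)}_D(P)=\frac{\#f^{-1}(\mathcal D)}{[F(P):F]},$$
where $\mathcal L$ extends the line bundle $L$ to $\mathcal X$. The following bounds hold for points of every degree.

| | Inequality | Range |
|---|---|---|
| Vojta [Vo2] | $h_K\le(2+\varepsilon)\,d+O(1)$ | curves |
| McQuillan, Yamanoi [Ga], [Ya] | $h_K\le(1+\varepsilon)\,d+O(1)$ | curves |
| Moriwaki [Mo] | $h_K\le c\,d+O(1)$ for some $c$, off a proper closed set | $X$ non-isotrivial, $\Omega^1_{X/F}$ ample |

For $A$ ample and $\varepsilon>0$, Vojta's conjecture [Vo3] predicts that
$$h_{K+D}(P)\le N^{(1)}_D(P)+d(P)+\varepsilon\,h_A(P)+O(1)\tag{0.1}$$
for points of *bounded* degree outside a proper closed subset. Proofs over number fields were announced in December 2026 by Alpöge and a collaborator, and by OpenAI [OA]. The latter work also contains a geometric inequality for curves.

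In higher dimension, the coefficient one of $d(P)$ fails if the degree is unbounded [Le]. In the geometric setting, Shimura curves force a coefficient of at least $\dim X$ [ACG]. We show that it is nevertheless correct, in every dimension and degree, for the solutions of a first order system.

A *first order system* on $X$ is a $\mathbb C$-derivation $\partial$ of $F(X)$ extending a nonzero derivation of $F$. A point $P$ is a *solution* if $\partial$ preserves the local ring of $P$ and its maximal ideal. In coordinates this reads $dx_i/dt=\Phi_i(t,x)$, with $\Phi_i$ rational on $X$.

**Theorem A.** *Let $\partial$ be a first order system on $X$, $A$ an ample line bundle, and $\varepsilon>0$. There is a proper closed subset $Z\supset D$ of $X$ such that (0.1) holds for all solutions $P\in X(\bar F)\setminus Z(\bar F)$. Neither $Z$ nor the $O(1)$ depends on the degree of $P$.*

We deduce this from a statement without error term $O(1)$. A *foliation* $\mathcal F$ on a smooth variety is a nonzero saturated involutive subsheaf $T_{\mathcal F}$ of the tangent bundle, and $K_{\mathcal F}=-\det T_{\mathcal F}$. An integral curve is *tangent* to $\mathcal F$ if, at its general point, $T_{\mathcal F}$ is a subbundle containing its tangent line. We write $g(C)$ for the geometric genus.

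**Theorem B.** *Let $\mathcal F$ be a foliation on a smooth complex projective variety $X$, $A$ an ample line bundle, and $\varepsilon>0$. There is a proper closed subset $Z\subset X$ such that every curve $C\not\subset Z$ tangent to $\mathcal F$ satisfies*

1. $K_X\cdot C\le K_{\mathcal F}\cdot C+\varepsilon\,A\cdot C$;
2. $K_X\cdot C\le 2g(C)-2+\varepsilon\,A\cdot C$, *if $\mathcal F$ has rank one.*

The fibres of a fibration show that both bounds are sharp. For foliated surfaces, inequalities of this kind go back to McQuillan [Mc] and Brunella [Br], whose arguments rest on the reduction of singularities. We use no information about the singularities of $\mathcal F$.

Equations of higher order lead to a larger constant. For curves on a surface of general type, Vojta's conjecture predicts $K_X\cdot C\le(4+\varepsilon)(g(C)-1)+O(1)$; see [ACG], [CR]. Let $X_r$ be the $r$-th stage of the Semple tower of a surface $X$ [De1]. By a *differential equation of order $r$* we mean a proper closed subset of $X_r$, such as a relation $\Phi(x,y,y',\dots,y^{(r)})=0$. Its *solutions* are the curves whose $r$-th lift lies in it.

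**Theorem C.** *Let $X$ be a smooth complex projective surface, $A$ an ample line bundle, and $\varepsilon>0$. All but finitely many solutions $C$ of a given differential equation of order $r\ge1$ satisfy*
$$K_X\cdot C\le(r+1)\max\{g(C)-1,\,0\}+\varepsilon\,A\cdot C.$$

Thus Vojta's constant $4$ holds for $r\le3$. The factor $r+1$ is optimal for $r=1,2,3$ (Remark 4.4). For points that satisfy no differential equation, we do not prove the conjecture of [Vo1] with the coefficient $\dim X$.

The proof reduces a given curve modulo a very large prime and uses the Witt jet spaces of Greenberg [Gr] and Buium [Bu]. The idea of using Witt jets for Vojta's conjecture is from [OA]. So is the fact that the row degrees of a typical Witt monomial concentrate, which parallels the averaging of Demailly [De2] and Cadorel [Ca]. I know [OA] only through the accounts in [GHX1] and [GHX2], and no result of it is used below. The sharp coefficients come from choosing an auxiliary section whose *leading term along the leaves* is typical, and then working with its leading coefficient.

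§1 describes Witt jets along a foliation, and §2 proves a zero estimate. §3 shows that a curve violating Theorem B lies in a divisor of bounded degree. Theorems A, B and C are proved in §4.

## 1. Witt jets along a foliation

Fix an integer $\ell\ge1$ and a prime $p>\ell$. Let $k=\bar{\mathbb F}_p$, and let $\mathfrak o$ be its ring of Witt vectors. For a $k$-algebra $R$, let $W(R)$ be the $\mathfrak o$-algebra of Witt vectors
$$a=(a_0,\dots,a_\ell)=\sum_jV^j[a_j].$$
We call $a_j$ the component of *level* $j$, and assign it the *degree* $p^j$.

The level $j$ component of $a+b$ is homogeneous of degree $p^j$, and equals $a_j+b_j$ plus a polynomial in the lower levels. Products are governed by
$$V^i[a]\cdot V^j[b]=V^{i+j}[a^{p^j}b^{p^i}].\tag{1.0.1}$$
In particular $[\lambda]a=(\lambda^{p^j}a_j)_j$, and the ideal $I(R)=\{a_0=0\}$ satisfies $I(R)^{\ell+1}=0$.

Let $X$ be smooth of relative dimension $n$ over $\mathfrak o$. Define the $k$-scheme $JX$ by $JX(R)=X(W(R))$. A function $g$ on $X$ gives a Witt vector $(g_0,\dots,g_\ell)$ of functions on $JX$. For a bundle $E$ in characteristic $p$, we write $E^{(j)}$ for its pull-back by the $j$-th power of the absolute Frobenius.

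**Lemma 1.1.** *Let $U\subset X$ be affine, with étale coordinates $x_1,\dots,x_n$. Then*
$$\mathcal O(JU)=\mathcal O(U_k)[x_{ij}:1\le i\le n,\ 1\le j\le\ell].$$
*Give $x_{ij}$ the weight $jp^j$ and $\mathcal O(U_k)$ the weight $0$. For $g\in\mathcal O(U)$ and $j\ge1$, the component $g_j$ has weight at most $jp^j$, and*
$$g_j=\sum_i(\partial g/\partial x_i)^{p^j}x_{ij}+(\text{a polynomial in the levels}<j).$$

*Proof.* The first assertion holds because $I(R)$ is nilpotent and $U\to\mathbb A^n$ is étale.

By the rules above, the Witt vectors whose level $j$ component has weight at most $jp^j$ for every $j$ form an $\mathfrak o$-subalgebra $W'$ of $W(\mathcal O(JU))$. It contains the $x_i$ and maps onto $\mathcal O(U_k)$ with nilpotent kernel. By étaleness it contains the image of $\mathcal O(U)$.

The formula for $g_j$ follows from (1.0.1) and Taylor's formula, on adding $V^j[e_i]$ to each $x_i$. □

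Weight and degree are different notions, and both will be used. By Lemma 1.1, the functions of weight at most $w$ form a vector bundle $\mathcal E_w$ on $X_k$. A local basis consists of the monomials with exponents in
$$\Sigma_w=\Big\{\alpha=(\alpha_{ij})\in\mathbb N^{n\ell}:\sum_{i,j} jp^j\alpha_{ij}\le w\Big\}.$$
The *row degrees* of $\alpha$ are $m_i(\alpha)=\sum_jp^j\alpha_{ij}$.

Let $\xi$ be a vector field on $U$, and let $z\in JU(R)$ and $u\in I(R)$. Define $e^{u\xi}z\in JU(R)$ by
$$g(e^{u\xi}z)=\sum_{b\le\ell}\frac{u^b}{b!}\,(\xi^bg)(z).$$
It lies over the same point of $U_k$ as $z$. Identities between formal flows that hold in characteristic zero remain valid here, since we truncate at order $\ell<p$.

Now let $T_{\mathcal F}\subset T_{X/\mathfrak o}$ be an involutive subbundle of rank $q$, with conormal bundle $N^*$. A function on $JX$ is *invariant* if it is invariant under $e^{u\xi}$ for all local sections $\xi$ of $T_{\mathcal F}$. Assume that $T_{\mathcal F}^*$ has a filtration with line bundle quotients $G_1,\dots,G_q$, and $N^*$ one with quotients $G_{q+1},\dots,G_n$. We write line bundles additively.

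**Lemma 1.2.** *The bundle $\mathcal E_w$ has a filtration indexed by $\Sigma_w$, whose quotient at $\alpha$ is $\sum_im_i(\alpha)G_i$, with the following properties. Let $L$ be a line bundle, and let $\sigma$ be a nonzero section of $\mathcal E_w\otimes L$ with leading index $\alpha$.*

1. *It determines a nonzero invariant section $\tau$ of $\mathcal E_w\otimes\big(L+\sum_{i\le q}m_i(\alpha)G_i\big)$.*
2. *If $q=1$ and $\xi$ generates $T_{\mathcal F}$, then, in the frame dual to $\xi$,*
$$\sigma(e^{u\xi}z)=\tau(z)\prod_ju_j^{\alpha_{1j}}+(\text{lower monomials in }u),\tag{1.2.1}$$
*for the lexicographic order with $u_\ell>\dots>u_1$.*

*Proof.* Choose local coordinates such that $T_{\mathcal F}$ has a basis $\xi_1,\dots,\xi_q$ dual to $dx_1,\dots,dx_q$. These fields commute, and $e^{\sum u_i\xi_i}$ adds $u_i$ to $x_i$. By Frobenius' theorem, the flow of any section of $T_{\mathcal F}$ preserves the orbits of this action.

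Each orbit contains exactly one point at which $x_1,\dots,x_q$ are Teichmüller vectors. It is reached by taking $u_i=[x_{i0}]-x_i$. For $i>q$, let $y_i$ be the value of $x_i$ at this point. Then $y_i\in W'$, and
$$y_{ij}=x_{ij}-\sum_{i'\le q}(\xi_{i'}x_i)^{p^j}x_{i'j}+(\text{lower levels}).$$
So we may use as variables the *tangential* $x_{ij}$ $(i\le q)$ and the *transversal* $y_{ij}$ $(i>q)$, with the same weights as before. The invariant functions are the polynomials in the transversal variables.

At level $j$, the two groups of variables correspond to bases of $(T^*_{\mathcal F})^{(j)}$ and $(N^*)^{(j)}$. Change them linearly so that they are adapted to the given filtrations. Order the variables with all tangential ones before all transversal ones. Within each group, order them by decreasing level, and within a level by the filtration.

A change of the choices multiplies each variable by a transition function of the corresponding $p^jG_i$, and adds a polynomial in later variables. Hence the lexicographic order on monomials defines the required filtration.

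View $\sigma$ as a polynomial in the tangential variables, and let $\tau$ be its leading coefficient. This proves (1). For (2), the flow fixes the transversal variables and sends $x_1$ to $x_1+(\xi x_1)u+\cdots$. □

## 2. A zero estimate

In this section the variables $x_{ij}$ include level $0$, and $k[x_{ij}]$ is graded by $\deg x_{ij}=p^j$. Let $R$ be a $k$-algebra that is a domain, and let $\phi\in W(R)^n$ have level zero part $\phi_0\in R^n$. With a generic $n$-tuple $\eta$ of Witt vectors, put
$$v(P)=\operatorname{ord}_\lambda P(\phi+[\lambda]\eta),\qquad P\in k[x_{ij}].$$
This is a valuation. On polynomials in the level zero variables, it is the multiplicity at $\phi_0$. Call $P\neq0$ *$\delta$-flat* if $v(P)>0$ and $v(P)\ge\delta\deg P$.

The next result plays the role of Roth's lemma. The point is that $N$ does not depend on $p$.

**Proposition 2.1.** *For $0<\delta\le1$ there is $N=N(n,\ell,\delta)$ with the following property. If $p\ge N$ and a $\delta$-flat polynomial exists, then some nonzero polynomial in $k[x_{10},\dots,x_{n0}]$ of degree at most $N$ vanishes at $\phi_0$.*

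We first need derivations that cost little.

**Lemma 2.2.** *There are derivations $\nabla_1,\dots,\nabla_n$ of $k[x_{ij}]$, homogeneous of degree $-1$, such that:*

1. *$\nabla_ix_{i'j}$ involves only variables of level less than $j$;*
2. *$v(\nabla_iP)\ge v(P)-1$;*
3. *if $\nabla_iP=0$ for all $i$, then $P$ is a $p$-th power.*

*Proof.* We treat one row $x_0,\dots,x_\ell$ at a time. The forms
$$\omega_j=\sum_{a\le j}x_a^{p^{j-a}-1}dx_a$$
are $p^{-j}$ times the differentials of the ghost components. So they form a basis of the translation invariant forms on the Witt group.

The dual invariant derivations $D_j$ have degree $-p^j$, and satisfy $D_jx_j=1$ and $D_jx_{j+1}=-x_j^{p-1}$. For $j<\ell$, the derivation $D_j^p$ is invariant of degree $-p^{j+1}$, and $D_j^px_{j+1}=-(p-1)!=1$. Thus $D_j^p=D_{j+1}$.

Let $\nabla_i$ be $D_0$ acting on the $i$-th row. Property (1) is clear. For (2), applying $\nabla_i$ in the variables $\eta$ to $P(\phi+[\lambda]\eta)$ gives $\lambda\cdot(\nabla_iP)(\phi+[\lambda]\eta)$. For (3), $P$ is killed by every $D_j$ in every row, so $dP=0$. □

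*Proof of Proposition 2.1.* List the variables by increasing level. We eliminate those of positive level one at a time.

Since $v$ and $\deg$ are additive, a $\delta$-flat polynomial has an irreducible $\delta$-flat factor $P$. Put $E=\deg P$. Suppose the last variable $z$ occurring in $P$ has level $j\ge1$. Then $E\ge p$.

By Lemma 2.2, some $P'=\nabla_iP$ is nonzero. It involves no variable after $z$, and it is prime to $P$ because its degree is smaller. If $p\ge2/\delta$, then $v(P)$ and $v(P')$ are both at least $\delta E/2$.

Let $Q\ne0$ be the resultant of $P$ and $P'$ with respect to $z$, and put $e=\deg_zP+\deg_zP'$. Then $1\le e\le2E/p^j$ and $\deg Q\le eE$.

To estimate $v(Q)$, write $P(z+T)=\sum_aP_aT^a$. Adding $T$ to the component of $\eta$ that corresponds to $z$ adds $\lambda^{p^j}T$ to $z$, and changes no other variable of level at most $j$. Hence
$$v(P_a)\ge v(P)-ap^j,$$
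and likewise for $P'$.

Now $Q$ is also the resultant of $P(z+T)$ and $P'(z+T)$ with respect to $T$. In their Sylvester matrix, the column of $T^b$ contains only coefficients of index $a\le b$. Therefore
$$v(Q)\ge\sum_{b=0}^{e-1}\max\{0,\ \delta E/2-bp^j\}\ge e\,\frac{\delta^2E}{16}.$$
The last inequality holds because the summand is nonincreasing in $b$, so its mean is at least its mean over the real interval $[0,2E/p^j]$. Thus $Q$ is $(\delta^2/16)$-flat and does not involve $z$.

After at most $n\ell$ steps we obtain a $\delta'$-flat polynomial $Q$ of level zero, with $\delta'=\delta'(n,\ell,\delta)>0$, provided $p\ge2/\delta'$.

We finish with a Frobenius argument in the manner of [HH]. Let $\mathfrak m$ be the ideal of $\phi_0$ over an algebraically closed field containing $R$. Choose a power $\pi\ge\deg Q$ of $p$, and put $m=\lceil n\pi/v(Q)\rceil$. Then $Q^m\in\mathfrak m^{n\pi}\subset\mathfrak m^{[\pi]}$. In the unique expression
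$$Q^m=\sum_{0\le b_i<\pi}x^bQ_b^{\pi},\qquad Q_b\in k[x_{10},\dots,x_{n0}],$$
every $Q_b$ therefore lies in $\mathfrak m$. Some $Q_b$ is nonzero, and $\deg Q_b\le m\deg Q/\pi\le n/\delta'+1$. □

## 3. Curves of large canonical degree

To treat the two parts of Theorem B together, put $e(C)=K_{\mathcal F}\cdot C$ in case (1) and $e(C)=2g(C)-2$ in case (2). A tangent curve is *$\varepsilon$-bad* if
$$K\cdot C>e(C)+\varepsilon\,A\cdot C.$$

We work in a family. Let $S$ be an integral affine scheme, flat and of finite type over $\mathbb Z$. Let $X\to S$ be smooth and projective, with geometrically connected fibres of dimension $n$, relative canonical class $K$, and a relatively ample bundle $A$. Suppose the generic fibre carries a foliation $\mathcal F$ of rank $q$.

After multiplying $A$ and shrinking $S$, we have the following data. They exist on the generic fibre and spread out.

- **(a)** An open set $X^\circ$, with complement of codimension at least two in each fibre, on which $T_{\mathcal F}$ is an involutive subbundle with filtrations as in §1. The $G_i$ extend to line bundles on $X$, with $\sum_iG_i=K$ and $\sum_{i\le q}G_i=K_{\mathcal F}$.
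- **(b)** A fibrewise birational morphism $X'\to X$, with $X'$ smooth and projective over $S$. The pull-back of $\Omega^1_{X/S}$ has a filtration with line bundle quotients $G'_1,\dots,G'_n$.
- **(c)** The bundles $T_{X/S}\otimes A$ and $A\pm G_i$ are globally generated.
- **(d)** A finite affine cover $(U_\nu)$ of $X$, with étale coordinates and trivializations of $A$ and the $G_i$ on each $U_\nu$.
- **(e)** A finite morphism $x:X\to\mathbb P^n_S$, and a polynomial $h$ that is nonzero on each fibre. The preimage $U$ of $\{h\ne0\}\subset\mathbb A^n_S$ lies in $X^\circ\cap\bigcap_\nu U_\nu$ and is étale over $\mathbb A^n_S$.

**Theorem 3.1.** *After shrinking $S$, for each $\varepsilon>0$ there is $N$ with the following property. If $C$ is an $\varepsilon$-bad curve in the fibre over a complex point of $S$, and $C$ meets $U$, then $x(C)$ lies in a hypersurface of degree at most $N$.*

We prepare three steps. In each of them we base change to an $\mathfrak o$-point of $S$, with $p>\ell$.

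We use a standard estimate. Fix finitely many line bundles on $X$ or on $X'$. Let $G$ be one of them, and let $L$ be an integral combination of them with coefficients at most $b\ge1$ in absolute value. After shrinking $S$, on every fibre
$$h^i(L)\le c\,b^n,\qquad|h^i(L+G)-h^i(L)|\le c\,b^{n-1},\tag{3.1.1}$$
with $c$ independent of the fibre. To see this, write each bundle as a difference of effective divisors, restrict to them, and use induction on the dimension. Only finitely many subschemes occur, and they spread out over $S$.

**Proposition 3.2.** (Auxiliary section) *For $0<\varepsilon<1$ there are $\ell\ge1$ and $0<\mu\le1$, independent of the $\mathfrak o$-point, with the following property. For large $w$, put*
$$M=\lfloor\mu w\rfloor,\qquad L=\lfloor\varepsilon M\rfloor A-MK.$$
*Then $\mathcal E_w\otimes L$ has a nonzero section on $X_k$ whose leading index $\alpha$ on $X_k^\circ$ satisfies $|m_i(\alpha)-M|\le\varepsilon M$ for all $i$.*

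Here the lower bound on $w$ may depend on the $\mathfrak o$-point.

*Proof.* Put $H_\ell=\sum_{j\le\ell}1/j$ and $\mu=H_\ell/(n\ell+1)$. For $\alpha\in\Sigma_w$, put $\Delta(\alpha)=\max_i|m_i(\alpha)-M|/M$.

*Concentration.* As $w\to\infty$, the points $(jp^j\alpha_{ij}/w)$ equidistribute in the standard simplex of dimension $n\ell$. A uniform point of this simplex has the law of $(e_{ij}/T)$. Here $T$ is a sum of $n\ell+1$ independent exponential variables of mean one, among them the $e_{ij}$. So the limit law of $m_i/M$ is that of
$$\frac{n\ell+1}{T}\cdot\frac1{H_\ell}\sum_j\frac{e_{ij}}j,$$
which does not involve $p$.

As $\ell\to\infty$, both factors tend to $1$ in $L^{2n}$. For the first, $T$ has a Gamma law. For the second, $H_\ell\to\infty$, while each cumulant of order at least two of $\sum_je_{ij}/j$ stays bounded. Given $0<\beta<1$, we may therefore fix $\ell$ so that, for large $w$, the mean of $\Delta^n$ over $\Sigma_w$ is at most $\beta^n$.

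*Lower bound.* By Lemma 1.1, $\mathcal E_w$ has a filtration with quotients of the form $\bigotimes_jS^{b_j}(\Omega^1)^{(j)}$. So the pull-back of $\mathcal E_w\otimes L$ to $X'_k$ has a filtration with quotients
$$L_\alpha=\lfloor\varepsilon M\rfloor A+\sum_i(m_i(\alpha)-M)G'_i,\qquad\alpha\in\Sigma_w.$$
Since $A$ is nef and big on $X'_k$, (3.1.1) gives, for large $w$,
$$h^0(L_\alpha)-h^1(L_\alpha)\ge M^n\Big(\frac{\varepsilon^n}{2\,n!}-c_1\Delta(\alpha)(1+\Delta(\alpha))^{n-1}\Big).$$
The function $h^0-h^1$ is superadditive in exact sequences. By Hölder's inequality,
$$h^0(X_k,\mathcal E_w\otimes L)\ge\#\Sigma_w\cdot M^n\Big(\frac{\varepsilon^n}{2\,n!}-2^nc_1\beta\Big).\tag{3.2.1}$$

*Upper bound.* Suppose every nonzero section has a leading index with $\Delta(\alpha)>\varepsilon$. For such $\alpha$, the quotient in Lemma 1.2, twisted by $L$, is $\lfloor\varepsilon M\rfloor A+\sum_i(m_i(\alpha)-M)G_i$. Its sections over $X_k^\circ$ extend to $X_k$. By (3.1.1), they form a space of dimension at most $c_2(\Delta(\alpha)M)^n$. Hence
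$$h^0(X_k,\mathcal E_w\otimes L)\le\#\Sigma_w\cdot M^nc_2\beta^n.$$
The constants $c_1,c_2$ are independent of $\ell$ and of the $\mathfrak o$-point. For small $\beta$ this contradicts (3.2.1). □

Let $\sigma$ be such a section, and write $m_i=m_i(\alpha)$. Lemma 1.2 gives a nonzero invariant section $\tau$ of $\mathcal E_w\otimes L'$ on $X_k^\circ$, where
$$L'=L+\sum_{i\le q}m_iG_i.$$
By (a), $\tau$ extends to $X_k$. If $q=1$, then (1.2.1) holds on all of $X_k$ by density.

Let $C$ be a smooth projective curve over $\mathfrak o$ with connected fibres. Let $f:C\to X$ be tangent to $\mathcal F$, of degree $d=A\cdot C>0$, with $f(C_k)$ meeting $U$. In case (2), assume also that $f^*T_{\mathcal F}\to f^*T_X$ factors through a map $f^*T_{\mathcal F}\to T_C$ that is nonzero on $C_k$.

Take a small affine open subset of $C$ with coordinate $t$, and let $R$ be the ring of functions on its Witt jet space. We write $t$ also for the universal point over $R$. Take étale coordinates $x$ near its image in $X$. There is a unique point of $JX$ over $R[\eta][[\lambda]]$ that reduces to $f(t)$ at $\lambda=0$ and has coordinates $x(f(t))+[\lambda]\eta$. We denote it by $f(t)+[\lambda]\eta$, and write
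$$\tau(f(t)+[\lambda]\eta)=\lambda^s\tau_s(t,\eta)+O(\lambda^{s+1}),\qquad\tau_s\ne0.$$

The series is nonzero, because this substitution is injective on $k[x_{ij}]$, and the functions on the chart of $JX$ form a domain algebraic over $k[x_{ij}]$. The polynomial $\tau_s$ is homogeneous of degree $s$ in $\eta$. Modulo $\lambda$, a change of coordinates multiplies $\eta$ by the Jacobian matrix at $f(t)$. So $s$ is independent of all choices.

**Proposition 3.3.** (Vanishing) *We have*
$$M\big(K\cdot C-e(C)\big)\le\big((n+4)\varepsilon M+7\ell s\big)\,d.$$

*Proof.* Group the terms of $\tau_s$ by their ordinary degrees $(b_\ell,\dots,b_0)$ in the levels of $\eta$. Let $\bar\tau$ be the lexicographically highest group, so that $\sum_jp^jb_j=s$.

Multiplying $\eta$ by a matrix $\Psi$ over $W(R)$ acts on level $j$ by the entrywise $p^j$-th power of $\Psi_0$, up to a polynomial in the lower levels of $\eta$. Thus $\bar\tau$ is a nonzero section, over $JC$, of the pull-back of
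$$\mathcal V=f^*L'\otimes\bigotimes_{j=0}^\ell S^{b_j}(f^*\Omega^1)^{(j)}.$$

*The section $\bar\tau$ descends to $C_k$.* It suffices to check this in a chart as in the proof of Lemma 1.2. Write $f_*\partial_t=\sum c_i(t)\xi_i$, and put $\theta=\partial_t+\sum c_i(t)\xi_i$ on $C\times X$. This field is tangent to the graph of $f$, so it preserves the ideal generated by $y=x-x\circ f$ near the graph.

Therefore $e^{u\theta}$ sends $(t,\,f(t)+[\lambda]\eta)$ to $(t+u,\,f(t+u)+[\lambda]\eta')$. Modulo $\lambda$ we have $\eta'=\Psi\eta$, for a matrix $\Psi$ with $\Psi_0=1$. On the factor $X$ this is a flow along the $\xi_i$, which leaves $\tau$ unchanged. Hence $\tau_s(t+u,\Psi\eta)=\tau_s(t,\eta)$, and so $\bar\tau(t+u,\eta)=\bar\tau(t,\eta)$.

Thus $\bar\tau\in H^0(C_k,\mathcal V)$. By (c), $\mathcal V$ embeds in a sum of copies of $f^*(sA+L')$. Consequently
$$0\le sd+L'\cdot C\le sd+M(K_{\mathcal F}-K)\cdot C+(n+1)\varepsilon Md.\tag{3.3.1}$$
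This proves case (1).

*Case (2).* Work near an arbitrary point of $C_k$. Let $\xi$ be a local generator of $T_{\mathcal F}$, and let $\rho\,\partial_t$ be its image in $T_C$. The functions $\rho_0$ define an effective divisor $\Gamma$ on $C_k$, with
$$\deg\Gamma=K_{\mathcal F}\cdot C-(2g-2)\le3d.$$
We claim that $\bar\tau$ vanishes along $(m_1-2\ell s)\Gamma$.

Put $\theta=\partial_t+\rho^{-1}\xi$. Near the graph we have $\theta y\in\rho^{-1}(y)$, and by induction $\theta^by\in\rho^{-b}(y)$. Since $\rho-[\rho_0]\in I(R)$, the binomial series gives
$$[\rho_0]^{2\ell}\rho^{-b}\in W(R)\qquad(b\le\ell).$$

Put $z=f(t)+[\lambda\rho_0^{2\ell}]\eta$. Take $u=(0,u_1,\dots,u_\ell)$ with indeterminate components. After inverting $\rho_0$, write $e^{u\theta}(t,z)=(t+u,z')$. The two facts just noted show that $z'=f(t+u)+[\lambda]\eta'$, where the components of $\eta'$ lie in $R[u,\eta][[\lambda]]$. Hence
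$$\sigma(z')\in R[u,\eta][[\lambda]].$$

On the other hand, $z'=e^{u'\xi}z$, where $u'=\int_t^{t+u}dt/\rho=u/\rho+\cdots$ is expanded to order $\ell$. So $u'_j$ is $\rho_0^{-p^j}u_j$ plus a polynomial in $u_1,\dots,u_{j-1}$. By (1.2.1), the coefficient of $\prod_ju_j^{\alpha_{1j}}$ in $\sigma(z')$ is $\rho_0^{-m_1}\tau(z)$. The coefficient of $\lambda^s$ in this series is $\rho_0^{2\ell s-m_1}\tau_s$, which is therefore regular. This proves the claim.

We may now replace the left side of (3.3.1) by
$$(m_1-2\ell s)\deg\Gamma\ \ge\ M\deg\Gamma-3(\varepsilon M+2\ell s)d.$$
This gives the stated inequality. □

**Lemma 3.4.** (Norm) *Use the coordinates $x$ of (e) on $U$. There is a nonzero $P\in k[x_{ij}]$ of degree at most $c_3w$ that is divisible by $\tau$ on $JU$. The constant $c_3$ depends on $\ell$, but not on $w$ or the $\mathfrak o$-point.*

*Proof.* Let $H$ be the pull-back to $X$ of the sum of $\{h=0\}$ and the hyperplane at infinity. Say that a function on $JU$ has *size* at most $m$ if its coefficients, as a polynomial in the variables of positive level, have poles bounded by $mH$.

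We claim that for a fixed function $g$ on $U$ over $S$, the component $g_j$ has size $O(p^j)$, uniformly in $p$.

Present the étale algebra $\mathcal O(U)$ over $\mathcal O(S)[x]$ by generators $\zeta$ and equally many equations $\Phi(x,\zeta)=0$, with invertible Jacobian matrix $\mathcal J$. Start from the Teichmüller lifts $[\zeta_0]$, and iterate
$$\zeta\mapsto\zeta-[\mathcal J_0^{-1}]\,\Phi(x,\zeta),$$
where the matrix is lifted entrywise. Each step corrects one more level, so $\ell$ steps give the Witt vectors $\zeta$ exactly.

Thus the Witt vector of $g$ is a polynomial of bounded degree, over $\mathfrak o$, in the $x_i$ and in Teichmüller lifts of fixed functions. The claim follows from the homogeneity of Witt addition and from (1.0.1).

On $U_\nu$, the section $\tau$ is a polynomial of weight at most $w$ in the Witt components of the coordinates of $U_\nu$, with regular coefficients. The coefficients of $L'$ in terms of $A$ and the $G_i$ are at most $w$ in absolute value. Applying the claim to these coordinates, for every $\nu$, shows that $\tau$ has size $O(w)$.

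Hence, for some $m=O(w)$, the coefficients of $h^m\tau$ are integral over $k[x_{10},\dots,x_{n0}]$ and have poles of order $O(w)$ at infinity. Take $P$ to be the norm of $h^m\tau$ under the finite morphism $x$. □

*Proof of Theorem 3.1.* It suffices to treat $(n+5)\varepsilon$-bad curves, with $\varepsilon<1$. Take $\ell$ and $\mu$ from Proposition 3.2, and $c_3\ge1$ from Lemma 3.4. Put $\delta=\varepsilon\mu/(14\ell c_3)$, and take $N$ from Proposition 2.1.

Suppose $C$ is such a curve, meeting $U$, and that $x(C)$ lies in no hypersurface of degree at most $N$. Let $f$ be its normalization. In case (2), local generators of $T_{\mathcal F}$ induce derivations of $C$, and these lift to the normalization [Se]. This gives the map $f^*T_{\mathcal F}\to T_{\tilde C}$.

Spread these objects out over a smooth $\mathbb Z$-algebra of finite type whose spectrum maps to $S$. After localizing, the hypotheses of Proposition 3.3 hold on every fibre. We may also assume that the monomials of degree at most $N$ in $x$ stay linearly independent on every fibre of the curve. Choose a closed point of residue characteristic $p>\max\{N,\ell\}$, and lift it to an $\mathfrak o$-point. The genus and the intersection numbers are unchanged.

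Now take $w$ large. Proposition 3.3 gives
$$s\ge\frac{\varepsilon M}{7\ell}\ge\delta c_3w.$$
Define $v$ as in §2, with $\phi=x(f(t))$. The polynomial $P$ of Lemma 3.4 has $v(P)\ge s$, so it is $\delta$-flat. By Proposition 2.1, a nonzero polynomial of degree at most $N$ vanishes on the reduction of $x(C)$. This is a contradiction. □

## 4. Proofs of Theorems A, B and C

**4.1. Proof of Theorem B.** We prove a statement for families, by induction on the relative dimension $n$.

> Let $X\to\Lambda$ be a smooth projective morphism of smooth complex varieties, with connected fibres. Let $\mathcal F$ be a foliation tangent to the fibres, and let $A$ be relatively ample. Then the $\varepsilon$-bad curves contained in fibres are not Zariski dense in $X$.

For $n=0$ there are no curves. Suppose $n\ge1$ and that the bad curves are dense.

After shrinking $\Lambda$, the family comes from one as in §3, with $\mathcal O(S)$ a finitely generated subring of $\mathcal O(\Lambda)$. By Theorem 3.1, to each bad curve $C$ meeting $U$ we can assign a hypersurface of degree $N$ containing $x(C)$. View it as a point $H_C$ of a fixed projective space $\mathbb P$.

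Let $Y$ be an irreducible component, dominating $X$, of the closure of $\bigcup_C C\times\{H_C\}$ in $X\times\mathbb P$. The curves of this union that lie in $Y$ are dense in $Y$. The fibres of $Y\to\Lambda\times\mathbb P$ have dimension less than $n$.

Resolve $Y$, take the Stein factorization, and shrink the base. We obtain a family $X^*\to\Lambda^*$ of the same kind, of smaller relative dimension, with a dominant morphism $\varphi:X^*\to X$. Its fibres contain a dense set of curves $C^*$ that map birationally onto bad curves $C$.

The vectors tangent to these fibres that $\varphi$ maps into $T_{\mathcal F}$ define a foliation $\mathcal F^*$. The general curve $C^*$ is tangent to it. Its rank lies between $1$ and $q$, since $\varphi$ is generically an immersion on fibres.

Generically, the conormal sheaf of $\mathcal F^*$ is spanned by $\varphi^*N^*$ and by forms from $\Lambda^*$. Likewise, $\Omega^1_{X^*}$ is spanned by $\varphi^*\Omega^1_X$ and by forms from $\Lambda^*$. Taking exterior products with suitable forms from $\Lambda^*$, and shrinking $\Lambda^*$ again, we find that
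$$(K_{X^*}-K_{\mathcal F^*})-\varphi^*(K_X-K_{\mathcal F})\qquad\text{and}\qquad K_{X^*}-\varphi^*K_X$$
are effective. So is $c\,\varphi^*A-A^*$, for a relatively ample $A^*$ and some $c>0$.

Outside a proper closed subset, the curves $C^*$ are therefore $(\varepsilon/c)$-bad for $\mathcal F^*$. This contradicts the induction hypothesis. Theorem B is the case where $\Lambda$ is a point. □

**4.2. Proof of Theorem A.** The derivation $\partial$ defines a foliation of rank one on $\mathcal X$. Outside a proper closed subset, the curves of solutions are tangent to it. We introduce the boundary by the covering argument of [Vo3].

Put $r=\dim\mathcal X$. Choose linearly equivalent divisors $\Delta_0\supset\mathcal D$ and $\Delta_1,\dots,\Delta_r$, with no common point, such that $\Delta=\sum\Delta_i$ has simple normal crossings. Let $g_i$ be a function with divisor $\Delta_i-\Delta_0$.

Adjoin $m$-th roots of the $g_i$, and resolve over $\Delta$. This gives a generically finite morphism $\pi:Y\to\mathcal X$, étale outside $\Delta$. We may take $Y$ smooth and $\Delta_Y=\pi^{-1}(\Delta)_{\rm red}$ with simple normal crossings. Locally $\Delta$ is defined by a Laurent monomial in the $g_i$, so $\Delta_Y\le\pi^*\Delta/m$. The logarithmic ramification formula then gives
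$$K_Y\ge\pi^*\big(K_{\mathcal X}+(1-\tfrac1m)\Delta\big),$$
with difference supported on $\Delta_Y$.

Let $C\not\subset\Delta$ be a tangent curve with normalization $f$, and let $C'\subset Y$ lie over it with degree $b$. By Hurwitz's formula,
$$2g(C')-2\le b\big(2g(C)-2+\#f^{-1}(\mathcal D)+(\Delta-\mathcal D)\cdot C\big).$$

Fix an ample bundle $\mathcal A$ on $\mathcal X$ and $\varepsilon'>0$. Choose $m$ so that $\frac12\varepsilon'\mathcal A-\Delta/m$ is ample. Apply Theorem B (2) to the pulled back foliation on $Y$. Since $\pi^*\mathcal A$ is big, its error term can be taken to be $\frac12\varepsilon'\pi^*\mathcal A\cdot C'$. Combining the three inequalities gives
$$(K_{\mathcal X}+\mathcal D)\cdot C\le2g(C)-2+\#f^{-1}(\mathcal D)+\varepsilon'\mathcal A\cdot C\tag{4.2.1}$$
for all tangent curves outside a proper closed subset.

Finally, $h_{\mathcal A}\le c\,h_A+O(1)$ for some $c>0$, by the positivity of geometric heights [Mo, Proposition 1.2]. Take $\varepsilon'=\varepsilon/c$ and divide (4.2.1) by $[F(P):F]$. □

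**4.3. Proof of Theorem C.** The Semple tower starts from $(X_0,V_0)=(X,T_X)$. The variety $X_j$ is the bundle of lines in $V_{j-1}$, and $V_j$ is an extension of $\mathcal O_{X_j}(-1)$ by $T_{X_j/X_{j-1}}$. Writing $u_j=\mathcal O_{X_j}(1)$, we have
$$K_{X_j}=K_{X_{j-1}}+\det V_{j-1}^*-2u_j,\qquad\det V_j^*=\det V^*_{j-1}-u_j.$$
Let $C_j$ be the lift of a curve $C$, and put $\chi=2g(C)-2$. Differentiating the lifts gives $u_j\cdot C_j\le\chi$. Hence, for $m\ge1$,
$$K_{X_{m-1}}\cdot C_{m-1}\ge m\,K_X\cdot C-\Big(\frac{m(m+1)}2-1\Big)\chi.\tag{4.3.1}$$

Suppose infinitely many solutions violate the stated inequality. They satisfy $\chi\le c\,A\cdot C$ for a constant $c$.

Let $m$ be the least integer such that infinitely many of them have lifts in a common proper closed subset of $X_m$. Then $1\le m\le r$. Let $Y_0$ be a component of dimension at least two of the closure of these lifts. By minimality, $Y_0$ dominates $X_{m-1}$, so it is generically finite over it.

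A point of $Y_0$ specifies a tangent line to $X_{m-1}$. These lines define a foliation of rank one on a resolution $Y$ of $Y_0$, as in [GHX1]. A dense set of lifted curves $C'\subset Y$ is tangent to it.

Outside a proper closed subset we have $K_Y\cdot C'\ge K_{X_{m-1}}\cdot C_{m-1}$. There the degree of $C'$ is also $O(A\cdot C)$, because some positive combination of $A$ and the $u_j$ is ample on $X_{m-1}$, hence big on $Y$. Theorem B (2) and (4.3.1) now give
$$K_X\cdot C\le\frac{m+1}2\,\chi+\varepsilon\,A\cdot C$$
for some of our curves. Since $m\le r$, this is a contradiction. □

**Remark 4.4.** For $r=1,2,3$ there are surfaces with ample canonical class that carry infinitely many solutions with $K_X\cdot C=(r+1)(g(C)-1)$.

- For $r=1$, take the fibres of a projection from a product of two curves of genus at least two.
- For $r=2$, take the totally geodesic curves on a compact ball quotient that contains infinitely many. They lift to lines, so they satisfy $y''=0$.
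- For $r=3$, take Shimura curves on a compact quotient of the bidisc, as in [ACG]. They lift to graphs of Möbius maps, so their Schwarzian derivative vanishes.

In the last two cases the equation descends to the quotient, and is algebraic by GAGA.
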